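\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\PSH}{{\rm PSH}}
\newcommand{\MA}{{\rm MA}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Green functions on compact K\"ahler manifolds]{Green functions with arbitrary poles on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq 2$. We show that every finite sum of Dirac masses with the right total mass is the Monge-Amp\`ere measure of an $\omega$-psh function which is continuous away from the poles. This solves the existence problem for quasi-plurisubharmonic Green functions posed by Coman and Guedj. The Lelong numbers at the poles can be prescribed anywhere in the interior of the range allowed by the classical obstructions. The proof combines a uniform stability theorem, obtained from quasi-psh envelopes, with a local construction that moves a fixed proportion of the Monge-Amp\`ere mass into a point.
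\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and set $V=\int_X\omega^n$. A basic question of pluripotential theory is to decide which positive measures of mass $V$ have the form $(\omega+dd^cu)^n$. Yau \cite{Yau78} treated smooth volume forms, Ko{\l}odziej \cite{Kol98} densities in $L^p$, and Guedj and Zeriahi \cite{GZ07} all measures that vanish on pluripolar sets. The theory was later extended to big classes \cite{BEGZ10}, to prescribed singularities \cite{DDL21}, and to some Hermitian manifolds \cite{Sal24}. In all these works the right-hand side is non-pluripolar.

The simplest measures left out are finite sums of Dirac masses. In a hyperconvex domain their potentials are the pluricomplex Green functions of Lempert, Demailly and Lelong \cite{Lem83,Dem87,Lel89}; see \cite{ACCH09,MAS26} for the local theory of measures on pluripolar sets. On compact manifolds, Coman and Guedj \cite{CG09} posed the problem of solving
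\begin{equation}\label{eq: main}
(\omega+dd^cg)^n=\sum_{i=1}^{\ell}m_i\,\delta_{p_i},\qquad m_i>0,\quad \sum_i m_i=V,
\end{equation}
with $g$ an $\omega$-psh function which is locally bounded away from the points $p_i$ (see also \cite{DGZ16}). They call the solutions Green functions.

For $n=1$ the equation is linear and always solvable. For $n\geq2$ the shape of the singularity is one of the unknowns. Indeed, a pole $\lambda\log|z|$ carries the mass $\lambda^n$, and $\lambda$ cannot exceed the Seshadri constant, which is often smaller than $V^{1/n}$. Solutions were constructed in \cite{CG09} on special manifolds, such as projective spaces and their products. One also gets a solution from $n$ sections of an ample line bundle with finitely many common zeros, but then the sections dictate the poles and the masses. We refer to \cite{PS14,MT19} for related constructions. As far as we know, the general problem was open even for one pole on a projective surface.

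We solve it for every K\"ahler class, every set of poles and every choice of masses. Let $\pi:Y\to X$ be the blow-up of $S=\{p_1,\dots,p_\ell\}$, with exceptional divisors $E_i$.

\begin{theorem}\label{main: green}
Let $n\geq2$, let $p_1,\dots,p_\ell\in X$ be distinct, and let $m_1,\dots,m_\ell>0$ have sum $V$. Then \eqref{eq: main} has a solution $g\in\PSH(X,\omega)$ which is finite and continuous on $X\setminus S$.

Moreover, if $\lambda_1,\dots,\lambda_\ell>0$ satisfy
\begin{equation}\label{eq: lelong}
\lambda_i^n<m_i\ \text{ for all } i,\qquad \pi^*\{\omega\}-\sum_i\lambda_i\{E_i\}\ \text{ is a K\"ahler class},
\end{equation}
then $g$ can be chosen with Lelong numbers $\nu(g,p_i)=\lambda_i$.
\end{theorem}

Condition \eqref{eq: lelong} holds for all small $\lambda_i>0$, so there are always uncountably many solutions modulo constants. For one pole it says that $\lambda_1$ is smaller than the Seshadri constant.

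The condition is sharp up to its boundary cases, which we do not treat. The Lelong numbers of any solution satisfy $\lambda_i^n\leq m_i$ by Demailly's comparison theorem. The class in \eqref{eq: lelong} is then nef, because replacing $g$ near $p_i$ by $\max(g,\lambda_i\log|z|-C)$ produces in it a positive current with bounded potentials.

The proof also allows an absolutely continuous part on the right-hand side, with no smallness assumption on the atoms.

\begin{corollary}\label{main: density}
Let $n\geq 2$, and let $m_i>0$ and $0\leq F\in L^p(X)$, $p>1$, satisfy $\int_XF\omega^n+\sum_im_i=V$. Then there is $u\in\PSH(X,\omega)$, finite and continuous on $X\setminus S$, such that
$$(\omega+dd^cu)^n=F\omega^n+\sum_im_i\delta_{p_i}.$$
\end{corollary}

To prove Theorem \ref{main: green}, we start from a potential whose mass outside $S$ is spread evenly over small balls around the poles. We then push this mass into the poles in infinitely many steps. At each step a local construction (Theorem \ref{thm: local}) moves a proportion of the mass that depends only on $n$. It requires the mass to be invariant under rotations, and it destroys this invariance. We restore the invariance by averaging the remaining mass and solving a new Monge-Amp\`ere equation. The singularities get more complicated at each step, so this correction must be controlled independently of them.

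The following theorem provides that control. Here $\MA(u)$ is the restriction of $(\omega+dd^cu)^n$ to $X\setminus S$, and $dV$ is a fixed volume form. The class $\cP(\psi)$ consists of the $\omega$-psh functions with the same singularities as $\psi$. Admissible functions are defined in Section \ref{sect: def}.

\begin{theorem}\label{main: stability}
Fix $a,A>0$. For each $j$, let $\psi_j$ be admissible and let $u_j,v_j\in\cP(\psi_j)$ satisfy
$$\MA(u_j)\leq A\,dV,\qquad \MA(v_j)\leq A\,dV,\qquad \int_X\MA(u_j)\geq a.$$
If $\MA(u_j)-\MA(v_j)\to0$ weakly, then $\operatorname{osc}_{X\setminus S}(u_j-v_j)\to0$.
\end{theorem}

Our proof takes its main idea from Salouf \cite{Sal24}. He uses the envelopes $P(u,v)$, $P(bu)$ and $P(bu-(b-1)v)$ to turn weak convergence into strong convergence when the Monge-Amp\`ere measures are dominated by a fixed measure and their masses are bounded from below. We use the same three envelopes and observe that the resulting constants do not depend on the singularities. These envelopes go back to \cite{RWN14,DDL21,LN22,GL22}, and they were used for uniform estimates in \cite{GL25}. Related uniform and quantitative estimates with prescribed singularities appear in \cite{DDL21,DV22}. We also use an integration by parts due to B{\l}ocki \cite{Blo03}. In the local construction, we perturb hypersurfaces by high powers of a coordinate, a device borrowed from Poletsky's theory of discs \cite{Pol91}.

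Section \ref{sect: poles} introduces the classes $\cP(\psi)$ and proves a quantitative domination principle in them. Theorem \ref{main: stability} is proved in Section \ref{sect: stability}, and the local construction is given in Section \ref{sect: local}. In Section \ref{sect: solutions} we combine the two to prove Theorem \ref{main: green} and Corollary \ref{main: density}.

\section{Monge-Amp\`ere measures with isolated poles}\label{sect: poles}

\subsection{Definitions}\label{sect: def}
We assume $n\geq2$, and write $dd^c=\frac{i}{\pi}\partial\bar\partial$ and $\omega_u=\omega+dd^cu$. Fix disjoint coordinate balls $\{|z|<3\}$ centered at the points $p_i$. Let $B_i(r)$ be the ball of radius $r$ in the $i$-th chart, and set $B(r)=\bigcup_iB_i(r)$. Let $dV$ be a smooth volume form equal to $(dd^c|z|^2)^n$ on $B(2)$, and set $|G|=\int_GdV$.

We use the Bedford-Taylor theory as presented in \cite{GZ17}. Recall that the $\omega$-psh functions with $\sup_Xu=0$ form a compact subset of $W^{1,1}(X)$, which is bounded in $L^q$ for every $q<\infty$.

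For $\omega$-psh functions that are locally bounded on $X\setminus S$, we use the following facts from \cite{Dem93}. The products $\omega_{u_1}\wedge\dots\wedge\omega_{u_k}$ are well-defined closed positive currents on $X$. They are symmetric in the factors, and continuous along decreasing sequences within this class of functions. The measure $\omega_u^n$ has mass $V$, and its atom at $p_i$ does not change if $u$ is modified by a bounded term near $p_i$. A psh function equal to $\max_l\delta_l\log|x_l|+O(1)$ in local coordinates $x_1,\dots,x_n$ has the atom $\delta_1\cdots\delta_n$ at the origin. We set
$$\MA(u)=\one_{X\setminus S}\,\omega_u^n.$$

We say that $\psi\in\PSH(X,\omega)$ is \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item The current $\pi^*\omega_\psi$ dominates a K\"ahler form on $Y$.
\item There is a map $\mu:\tilde X\to X$, composed of $\pi$ and of blow-ups with smooth centers over $S$, such that $\mu^*\omega_\psi=[D]+R$. Here $D$ is an effective real divisor over $S$, and $R$ is a closed positive current with locally bounded potentials.
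\end{itemize}
For such a $\psi$ we put
$$\cP(\psi)=\{u\in\PSH(X,\omega):\ u-\psi\text{ is bounded on }X\setminus S\}.$$
All functions in $\cP(\psi)$ have the same atoms and the same Lelong numbers at $S$.

\begin{prop}\label{prop: basic}
Let $\psi$ be admissible.
\begin{enumerate}
\item For $u_1,\dots,u_n\in\cP(\psi)$, the mass of $\omega_{u_1}\wedge\dots\wedge\omega_{u_n}$ on $X\setminus S$ equals $\int_X\MA(\psi)$. Integration by parts on $X\setminus S$ is valid for differences of functions in $\cP(\psi)$, against products of such currents.
\item If $0\leq f\in L^p$, $p>1$, and $\int_Xf\,dV=\int_X\MA(\psi)$, then $\MA(u)=f\,dV$ has a solution $u\in\cP(\psi)$. It is unique up to a constant, and continuous on $X\setminus S$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $R=\theta+dd^c\tilde\psi$, with $\theta$ smooth and $\tilde\psi$ bounded. The map $u\mapsto(u-\psi)\circ\mu+\tilde\psi$ identifies $\cP(\psi)$ with the set of bounded $\theta$-psh functions on the compact K\"ahler manifold $\tilde X$. Their Bedford-Taylor products do not charge $\mu^{-1}(S)$. This gives (1).

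We have $R\geq\kappa\mu^*\omega$ for some $\kappa>0$. Also, $\mu^*\omega$ is cohomologous to $\tilde\omega+[D']$, with $\tilde\omega$ K\"ahler and $D'$ an effective real divisor over $S$. Hence $R-\kappa\mu^*\omega+\kappa(\tilde\omega+[D'])$ is a K\"ahler current in $\{\theta\}$ with zero Lelong numbers outside $\mu^{-1}(S)$. So $\{\theta\}$ is big, and its ample locus contains $\tilde X\setminus\mu^{-1}(S)$.

In a big class, the Monge-Amp\`ere equation with an $L^p$ density has a solution with minimal singularities, unique up to a constant \cite[Theorems A and B]{BEGZ10}. This solution is continuous on the ample locus \cite[Theorem D]{DDG14}. In $\{\theta\}$, the potentials with minimal singularities are the bounded ones. This gives (2).
\end{proof}

\subsection{Envelopes}
Let $P(h)$ denote the largest $\omega$-psh function lying below $h$ outside a pluripolar set, and put $P(u,v)=P(\min(u,v))$. We need two standard facts; see \cite[Theorem 2.3 and Corollary 2.2]{Sal24} or \cite{DDL23}. If $h$ is quasi-continuous and $P(h)\in\PSH(X,\omega)$, then
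\begin{equation}\label{eq: contact}
\MA(P(h))\ \text{ is carried by }\ \{P(h)=h\}.
\end{equation}
If $v\leq u$ are $\omega$-psh, then
\begin{equation}\label{eq: max}
\one_{\{v=u\}}\MA(v)\leq\one_{\{v=u\}}\MA(u).
\end{equation}
We only apply them to functions that are locally bounded on $X\setminus S$.

The first lemma concerns the envelope with prescribed singularities of \cite{RWN14}.

\begin{lemma}\label{lem: rooftop}
Let $\psi,\varphi$ be admissible, and let $u\in\cP(\psi)$ satisfy $\varphi\leq u$. Among the $\omega$-psh functions $v$ with $v\leq u$ and $v\leq\varphi+O(1)$ there is a largest one, denoted by $P[\varphi](u)$. This function $v$ belongs to $\cP(\varphi)$, and it satisfies
$$\varphi\leq v\leq u,\qquad \MA(v)\leq\one_{\{v=u\}}\MA(u).$$
\end{lemma}

\begin{proof}
On the manifold $\tilde X$ associated with $\varphi$, each competitor defines a $\theta$-psh function, as in the last proof. Since the competitors lie below $u$, these functions are uniformly bounded from above on a fixed open set away from $\mu^{-1}(S)$. By compactness, they are uniformly bounded from above on $\tilde X$. So all competitors lie below $\varphi+C$ for a single constant $C$.

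It follows that $v=P(u,\varphi+C+1)$ is the largest competitor. It satisfies $\varphi\leq v\leq\varphi+C$, so its contact set in $X\setminus S$ is $\{v=u\}$. We conclude by \eqref{eq: contact} and \eqref{eq: max}.
\end{proof}

Fix $a,A>0$. Let $\cK$ be the set of functions $u$ that belong to $\cP(\psi)$ for some admissible $\psi$ and satisfy
$$\MA(u)\leq A\,dV,\qquad\int_X\MA(u)\geq a.$$
A constant is called \emph{uniform} if it depends only on $X,\omega,dV,a$ and $A$. By Chebyshev's inequality there is a uniform $T>0$ such that
\begin{equation}\label{eq: T}
\MA(u)(\{u<-T\})\leq a/2\qquad\text{if } u\in\cK\text{ and }\sup_Xu=0.
\end{equation}
The next lemma is a quantitative form of the argument in \cite[Proposition 2.5]{Sal24}; see also \cite{DDL21}.

\begin{lemma}\label{lem: kahler current}
There is a uniform $\kappa\in(0,1)$ with the following property. If $u\in\cK$ and $\sup_Xu=0$, then there is an $\omega$-psh function $\chi\leq u$ with $\omega_\chi\geq\kappa\omega$ and $\sup_X\chi\geq-T$.
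\end{lemma}

\begin{proof}
Choose $b>1$ with $b^n(V-a/2)<V$. For $k>T$, put $u_k=\max(u,-k)$ and $\phi_k=P(bu_k)$. The function $\phi_k/b$ is $\omega$-psh and lies below $u_k$. By \eqref{eq: contact} and \eqref{eq: max},
$$\omega_{\phi_k}^n\leq b^n\one_{\{\phi_k=bu_k\}}\omega_{u_k}^n.$$
If $\sup_X\phi_k<-bT$, the contact set does not meet $\{u\geq-T\}$. By plurifine locality and \eqref{eq: T}, the latter set has mass at least $a/2$ for $\omega_{u_k}^n$. This gives $V\leq b^n(V-a/2)$, which is false. Hence $\phi_k$ decreases to an $\omega$-psh function $\phi\leq bu$ with $\sup_X\phi\geq-bT$. We take $\chi=\phi/b$ and $\kappa=1-1/b$.
\end{proof}

\subsection{A quantitative domination principle}
The proof of \cite[Theorem 1.3]{Sal24} lets $b$ tend to infinity in $P(bu-(b-1)v)$. Stopping at a suitable finite $b$ gives an estimate.

\begin{theorem}\label{thm: domination}
Let $\psi$ be admissible, and let $u,v\in\cP(\psi)$ with $u\in\cK$. Assume that
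$$e:=\MA(u)(\{u<v\})\leq\frac12\int_X\MA(u).$$
Then $v\leq u+Ce^{1/(2n)}$ for a uniform constant $C$.
\end{theorem}

\begin{proof}
We may assume $\sup_Xu=0$. Put $m=\int_X\MA(u)$. For $s\geq0$, set
$$v_s=\max(u,v-s),\qquad h_s=v_s-u\geq 0,\qquad e(s)=\MA(u)(\{h_s>0\})\leq m/2.$$
Let $b\geq(3/2)^{1/n}$ be any number such that $b^ne(s)\leq3m/4$. Consider
$$\phi=P(bu-(b-1)v_s)=P(u-(b-1)h_s)\in\cP(\psi),$$
and let $G$ be its contact set. We have $b^{-1}\phi+(1-b^{-1})v_s\leq u$, with equality on $G$. So \eqref{eq: contact} and \eqref{eq: max} give $\MA(\phi)\leq b^n\one_G\MA(u)$.

The total mass of $\MA(\phi)$ is $m$, and its mass on $\{h_s>0\}$ is at most $3m/4$. Hence $G_0=G\cap\{h_s=0\}$ has mass at least $m/4$. Since $\phi\leq u$ with equality on $G_0$, a second use of \eqref{eq: max} gives $|G_0|\geq a/(4A)$. The $L^1$ norm of $u$ is uniformly bounded, so $\sup_X\phi\geq\sup_{G_0}u\geq-C$. Therefore $\int_X|\phi|^{2n}dV\leq C$. As $\phi\leq-(b-1)h_s$ almost everywhere, and $b/(b-1)$ is bounded, we obtain
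\begin{equation}\label{eq: decay}
|\{h_s>t\}|\leq C(bt)^{-2n},\qquad t>0.
\end{equation}

If $e(s)>0$, we take $b^n=3m/(4e(s))$. This gives $e(s+t)\leq C_1t^{-2n}e(s)^2$ with $C_1$ uniform. In particular $e(s+t)\leq e(s)/2$ for $t=(2C_1e(s))^{1/(2n)}$. Iterating from $s=0$ and summing a geometric series, we find $s\leq Ce^{1/(2n)}$ with $e(s)=0$.

For this $s$, every large $b$ is allowed in \eqref{eq: decay}. Thus $v\leq u+s$ almost everywhere, and hence everywhere.
\end{proof}

\section{Uniform stability of Monge-Amp\`ere potentials}\label{sect: stability}

We will need the following form of B{\l}ocki's argument \cite{Blo03}. In this section, integrals of products of currents are taken over $X\setminus S$.

\begin{lemma}\label{lem: blocki}
Let $\psi_j$ be admissible, and let $u_j,v_j,\rho_j\in\cP(\psi_j)$. Assume that $h_j=u_j-v_j$ and $\rho_j-u_j$ are bounded independently of $j$. If $\int h_j(\MA(v_j)-\MA(u_j))\to0$, then
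$$\int dh_j\wedge d^ch_j\wedge\omega_{\rho_j}^{n-1}\to0.$$
\end{lemma}

\begin{proof}
We drop the index $j$ and use Proposition \ref{prop: basic}(1). For $0\leq k\leq n-1$, set
$$I_k=\sum_{l=0}^{n-1-k}\int dh\wedge d^ch\wedge\omega_\rho^k\wedge\omega_u^l\wedge\omega_v^{n-1-k-l}.$$
The assumption says that $I_0\to0$. Let $\Theta=\omega_\rho^k\wedge\omega_u^l\wedge\omega_v^{n-2-k-l}$. Integration by parts gives
$$\int dh\wedge d^ch\wedge(\omega_\rho-\omega_u)\wedge\Theta=\int dh\wedge d^c(\rho-u)\wedge(\omega_u-\omega_v)\wedge\Theta$$
and
$$\int d(\rho-u)\wedge d^c(\rho-u)\wedge(\omega_u+\omega_v)\wedge\Theta\leq4V\sup|\rho-u|.$$
By the Cauchy-Schwarz inequality, $I_{k+1}\leq I_k+C\sqrt{I_k}$ with $C$ independent of $j$. Hence $I_{n-1}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main: stability}]
Both $u_j$ and $v_j$ belong to $\cK$. We normalize them by $\sup_Xu_j=\sup_Xv_j=0$, and set $h_j=u_j-v_j$. Since $\{u_j<v_j-T\}\subset\{u_j<-T\}$, Theorem \ref{thm: domination} and \eqref{eq: T} give a uniform lower bound for $h_j$. By symmetry, $|h_j|\leq C$.

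It suffices to show that every subsequence has a further subsequence along which the conclusion holds. So we may assume $h_j\to h$ in $W^{1,1}$. The densities of $\MA(v_j)-\MA(u_j)$ are uniformly bounded, and hence tend to zero in the weak-$*$ topology of $L^\infty$. Therefore $\int h_j(\MA(v_j)-\MA(u_j))\to0$.

Let $\chi_j\leq u_j$ be given by Lemma \ref{lem: kahler current}. Fix $L>0$, and apply Lemma \ref{lem: blocki} to $\rho_j=\max(\chi_j,u_j-L)$. On the plurifine open set $\{\chi_j>-L\}$, the function $\rho_j$ equals $\max(\chi_j,-L)$, and we have $\omega+dd^c\max(\chi_j,-L)\geq\kappa\omega$. Plurifine locality thus yields
$$\int_{\{\chi_j>-L\}}dh_j\wedge d^ch_j\wedge\omega^{n-1}\to0.$$
Moreover $|\{\chi_j\leq-L\}|\leq C/L$, because $-T\leq\sup_X\chi_j\leq0$. As $L$ is arbitrary, $dh_j\to0$ in measure. So $h$ is a constant $c$.

For $\e>0$, we now have
$$\MA(u_j)(\{u_j<v_j+c-\e\})\leq A\,|\{h_j<c-\e\}|\to0.$$
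Theorem \ref{thm: domination} gives $\inf h_j\geq c-\e-o(1)$. Exchanging $u_j$ and $v_j$ gives $\sup h_j\leq c+\e+o(1)$, which ends the proof.
\end{proof}

\section{Local concentration of Monge-Amp\`ere mass}\label{sect: local}

In this section we work in $\C^k$, with coordinates $x=(w,t)\in\C\times\C^{k-1}$. We identify real $(1,1)$-forms with Hermitian forms, so that $dd^c|H|^2=|dH|^2$ when $H$ is holomorphic. We put $\beta=dd^c|x|^2$ and $\det\alpha=\alpha^k/\beta^k$. If two quasi-psh functions satisfy $dd^c\gamma\geq-\Theta$, where $\Theta$ has bounded measurable coefficients, then so does their maximum. This is seen by convolution.

A \emph{box} is a set $W=\{a<|w|<b\}\times U$, where $0<a<b$ and $U$ is a product of $k-1$ open squares. We write $\widehat W=\{|w|<b\}\times U$.

A \emph{well} is a compactly supported quasi-psh function $\gamma$, continuous as a map $\C^k\to[-\infty,0]$, with the following property. It has finitely many poles, all lying on $\{w=0\}$, and near each of them
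$$\gamma=\max_{1\leq l\leq k}\delta_l\log|x_l|+O(1)$$
for some local holomorphic coordinates $x_l$ and rational numbers $\delta_l>0$. We denote by $M(\gamma)$ the sum of the products $\delta_1\cdots\delta_k$ over all poles.

\begin{theorem}\label{thm: local}
For each $k\geq1$ there is $c_k>0$ with the following property. Let $W\subset\C^k$ be a box, and let $\alpha$ be a continuous positive definite $(1,1)$-form on $\overline W$ with $\det\alpha\geq\kappa>0$. For every $\e>0$ there is a well $\gamma$, with compact support in $\widehat W$, such that
$$dd^c\gamma\geq-\one_W\alpha-\e\beta,\qquad M(\gamma)\geq c_k\,\kappa\int_W\beta^k.$$
If $k\geq2$, we can also require that $\int|\gamma|\beta^k\leq\e$, and that the poles avoid a given finite set.
\end{theorem}

What matters is that $c_k$ does not depend on the eigenvalues of $\alpha$. The proof is by induction on $k$. We use hypersurfaces which are almost flat near $\{w=0\}$ but have very large volume in a thin layer of $W$. A small Lelong number along them then uses a fixed share of $\alpha$ in $W$, and costs almost nothing elsewhere.

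\begin{proof}
Let $k=1$. Choose a concentric annulus $W'\Subset W$ with at least half the area of $W$, such that $m=\kappa\int_{W'}\beta$ is rational. The function
$$\gamma(w)=\kappa\int_{W'}\min(\log|w/\zeta|,0)\,\beta(\zeta)$$
is a well, with $M(\gamma)=m$ and $dd^c\gamma=m\delta_0-\kappa\one_{W'}\beta$. We now let $k\geq2$ and assume the result in dimension $k-1$.

\medskip
{\bf Step 1.} We reduce to the case where the coefficients of $\alpha$ depend only on $\arg w$.

Cut $W$, up to a null set, into finitely many small boxes. In each of them pick a point $(w_0,t_0)$, and replace $\alpha$ by the form with coefficients $\frac12\alpha(|w_0|w/|w|,t_0)$. If the boxes are small enough, the new form is at most $\alpha$ there. Its determinant is at least $2^{-k}\kappa$. If the theorem holds for these forms, we add the resulting wells, chosen with a smaller $\e$ and with distinct poles.

So we may assume that $\alpha$ is defined on $\{w\neq0\}$ and depends only on $\arg w$. Let $\|\cdot\|$ be the dual norm of $\alpha$ on $(1,0)$-forms, so that $|\vartheta|^2\leq\|\vartheta\|^2\alpha$. Write $x=(x',y)$ with $y\in\C$, and $U=U'\times Q$. Let $Q'$ be the square with the same center as $Q$ and half its side.

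\medskip
{\bf Step 2.} We construct the hypersurfaces.

By the Weierstrass theorem, there is a Laurent polynomial $\xi$ such that
$$1<|\xi(w/|w|)|\,\|dw\|<2\qquad\text{for } w\neq0.$$
Fix $a'\in(a,b)$ such that $\{a'<|w|<b\}$ has more than half the area of $\{a<|w|<b\}$. For a large integer $N$, put $r_j=b\exp(-j/N)$ and $J=\{j\geq0:r_{j+1}\geq a'\}$. Then $\#J=O(N)$. For $j\in J$, define
$$W_j=\{r_{j+1}<|w|<r_j\}\times U'\subset\C^{k-1},\qquad H_j=y-N^{-1/4}r_j\,\zeta^N\xi(\zeta),\quad \zeta=w/r_j.$$
For large $N$, the sets $W_j\times Q$ fill at least half the volume of $W$. Each $H_j$ is a polynomial, equal to $y$ on $\{w=0\}$, and
\begin{equation}\label{eq: close}
|H_j-y|\leq\tfrac12\operatorname{dist}(Q',\partial Q)\qquad\text{when }|w|\leq r_j.
\end{equation}
We have $dH_j=dy-q_j\,dw$, where $q_j=N^{3/4}\zeta^{N-1}\big(\xi(\zeta)+N^{-1}\zeta\xi'(\zeta)\big)$.

There is $\rho<1$ such that $1\leq|\xi+N^{-1}\zeta\xi'|\,\|dw\|\leq3$ for $\rho\leq|\zeta|\leq1$ and all large $N$. For $|\zeta|\leq\rho$, the factor $|\zeta|^{N/2-1}$ absorbs the pole of $\xi$ and any fixed constant. Since $\|dy\|$ is bounded, we get for large $N$
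\begin{align}
|q_j|\,\|dw\|&\leq3N^{3/4}|\zeta|^{N/2}&&\text{when }0<|w|\leq r_j,\label{eq: upper}\\
\|dH_j\|&\geq\tfrac13N^{3/4}&&\text{when }r_{j+1}\leq|w|\leq r_j.\label{eq: lower}
\end{align}
By \eqref{eq: upper},
$$N^{-3/2}|dH_j|^2\leq2N^{-3/2}|dy|^2+18\,|w/r_j|^N\alpha\qquad\text{when }0<|w|\leq r_j.$$
The sum of $|w/r_j|^N$ over the $j\in J$ with $r_j>|w|$ is less than $2$. When $|w|\leq a$, it is at most $\#J\,(a/a')^N$. Thus, for large $N$,
\begin{equation}\label{eq: sum}
N^{-3/2}\sum_{j\in J}\one_{\{|w|<r_j\}}|dH_j|^2\leq36\,\one_W\alpha+\e\beta\qquad\text{on }\widehat W.
\end{equation}
From now on $N$ is fixed. We put $\e'=\e/(2\#J)$.

\medskip
{\bf Step 3.} We apply the induction hypothesis on the hypersurfaces.

The change of variables $x\mapsto(x',H_j)$ has Jacobian $1$. Let $\alpha_j$ be the restriction of $\alpha$ to a level set of $H_j$, written in the coordinates $x'$. It is the same for all level sets. Cramer's rule and \eqref{eq: lower} give
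$$\det\alpha_j=\|dH_j\|^2\det\alpha\geq\tfrac19\kappa N^{3/2}\qquad\text{on }\overline{W_j}.$$
For any vector $Z$, the vector $Z-dH_j(Z)\partial_y$ is tangent to a level set and has the same $x'$-component as $Z$. Hence, as forms on $\C^k$,
$$\tfrac14\alpha_j\leq\tfrac12\alpha+K|dH_j|^2,\qquad K=\sup\alpha(\partial_y,\partial_y).$$
We apply the theorem in dimension $k-1$ to $W_j$, $\alpha_j/4$ and $\e'$. This gives wells $\gamma_j(x')$ with compact support in $\widehat W_j$, such that
\begin{equation}\label{eq: induction}
M(\gamma_j)\geq\frac{c_{k-1}}{9\cdot4^{k-1}}\,\kappa N^{3/2}\int_{W_j}(dd^c|x'|^2)^{k-1}
\end{equation}
and, on $\C^k$,
\begin{equation}\label{eq: floor}
dd^c\gamma_j+K|dH_j|^2\geq-\tfrac12\one_{W_j\times\C}\,\alpha-\e'\beta.
\end{equation}

\medskip
{\bf Step 4.} We extend these wells to thin tubes around many level sets.

Fix a smooth function $\tau:\mathbb{R}\to(-\infty,0]$ with $0\leq\tau'\leq1$, such that $\tau=0$ on $[0,\infty)$ and $\tau'=1$ on $(-\infty,-1]$. There is an absolute constant $C_0>0$ with $dd^c\tau(\log|\zeta|)\geq-C_0|d\zeta|^2$ on $\C$. Choose $\chi_j\in C_c^\infty(\widehat W_j)$ with $0\leq\chi_j\leq1$ and $\chi_j=1$ near $\operatorname{supp}\gamma_j$.

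Let $\eta>0$ be small. Then let $s\in(0,\eta)$ be much smaller, and such that
$$\delta:=\frac{s^2}{72\,C_0N^{3/2}}$$
is rational. In particular we assume $\delta<\eta/2$ and $4Ks^2\leq\eta/2$. Choose finite sets $\Lambda_j\subset Q'$, each $4s$-separated, with
\begin{equation}\label{eq: count}
\#\Lambda_j\geq\frac{\operatorname{area}(Q)}{100\,s^2}.
\end{equation}
We take them pairwise disjoint, and disjoint from the $y$-coordinates of the given finite set. Generic translates of a square lattice will do.

For $c\in\Lambda_j$, let $\mathcal{T}_{j,c}=\{x'\in\widehat W_j,\ |H_j-c|<2s\}$. By \eqref{eq: close} this tube lies in $\widehat W$ for small $s$. On it we define
$$\phi=\gamma_j-\chi_j^2\,\big(\eta-K|H_j-c|^2\big),\qquad
\gamma_{j,c}=\max\Big(\delta\,\tau\Big(\log\frac{|H_j-c|}{s}\Big),\ \delta\,\tau\Big(\frac{\phi}{\delta}\Big)\Big).$$
The function $\gamma_{j,c}$ vanishes where $|H_j-c|\geq s$, and where $\chi_j=0$. We extend it by zero to $\C^k$.

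The first entry of the maximum has $dd^c\geq-\frac1{72}N^{-3/2}|dH_j|^2$. We claim that the second one satisfies
\begin{equation}\label{eq: second}
dd^c\big(\delta\,\tau(\phi/\delta)\big)\geq-\tfrac12\one_{W_j\times\C}\,\alpha-\e'\beta\qquad\text{on }\mathcal{T}_{j,c}.
\end{equation}
In the interior of $\{\chi_j=1\}$ we have $\phi\leq-\eta/2<-\delta$. There $\delta\tau(\phi/\delta)-\phi$ is constant, and \eqref{eq: second} is \eqref{eq: floor}.

Outside $\operatorname{supp}\gamma_j$, the function $\phi$ is smooth and $|\phi|\geq\chi_j^2\eta/2$. Since $|H_j-c|<2s<2\eta$, differentiation gives
$$dd^c\phi\geq-C\eta\beta,\qquad d\phi\wedge d^c\phi\leq C\chi_j^2\eta^2\beta\leq2C\eta|\phi|\beta,$$
with $C$ independent of $\eta$, $s$ and $c$. In the first inequality we have dropped the nonnegative term $\chi_j^2K|dH_j|^2$. The factor $\tau''(\phi/\delta)$ vanishes unless $|\phi|\leq\delta$. Therefore
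$$dd^c\big(\delta\,\tau(\phi/\delta)\big)=\tau'\,dd^c\phi+\delta^{-1}\tau''\,d\phi\wedge d^c\phi\geq-C'\eta\beta,$$
with $C'$ again independent of $\eta$, $s$ and $c$. This proves \eqref{eq: second} when $\eta$ is small.

\medskip
{\bf Step 5.} We check that $\gamma=\sum_{j\in J}\sum_{c\in\Lambda_j}\gamma_{j,c}$ has the required properties.

By Step 4,
$$dd^c\gamma_{j,c}\geq-\one_{\mathcal{T}_{j,c}}\Big(\tfrac1{72}N^{-3/2}|dH_j|^2+\tfrac12\one_{W_j\times Q}\,\alpha+\e'\beta\Big).$$
For fixed $j$ the tubes are disjoint, and the sets $W_j\times Q$ are disjoint subsets of $W$. Summing and using \eqref{eq: sum}, we get $dd^c\gamma\geq-\one_W\alpha-\e\beta$.

The poles of $\gamma_{j,c}$ are the points $(x',c)$ with $x'$ a pole of $\gamma_j$. They avoid the given finite set, and different pairs $(j,c)$ have different poles. Near such a point,
$$\gamma=\max\big(\gamma_j,\ \delta\log|H_j-c|\big)+O(1).$$
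So $\gamma$ is a well, and $M(\gamma)=\delta\sum_j\#\Lambda_j\,M(\gamma_j)$. When we insert \eqref{eq: induction} and \eqref{eq: count}, the factors $s^2$ and $N^{3/2}$ cancel. The sets $W_j\times Q$ fill at least half of $W$, so $M(\gamma)\geq c_k\kappa\int_W\beta^k$ with $c_k$ depending only on $k$.

Finally, $|\gamma_{j,c}|\leq\delta\,|\tau(\log(|H_j-c|/s))|$ on $\mathcal{T}_{j,c}$, so its integral is $O(\delta s^2)$. As $\#\Lambda_j=O(s^{-2})$, we get $\int|\gamma|\beta^k=O(\delta)$. This is at most $\e$ for small $s$.
\end{proof}

\section{Solutions to Monge-Amp\`ere equations with Dirac masses}\label{sect: solutions}

We fix $m_i$ and $\lambda_i$ as in Theorem \ref{main: green}. For $0<r\leq1$, put $\Sigma_r=B(r)\setminus\overline{B(r/2)}$.

We say that $u$ is \emph{$r$-balanced} if it belongs to $\cP(\psi)$ for some admissible $\psi$ and has the following properties.
\begin{itemize}
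\item For every $i$, we have $\nu(u,p_i)=\lambda_i$ and $\omega_u^n(B_i(r))=m_i$.
\item We have $\MA(u)=f\,dV$, where $f$ is bounded, vanishes outside $B(r)$, and is a positive constant on each $B_i(r/2)$.
\item The density $f$ is locally constant outside a closed null set, and invariant under the rotations $z\mapsto\zeta z$, $|\zeta|=1$, of each ball.
\end{itemize}
By Proposition \ref{prop: basic}, such a function is continuous on $X\setminus S$. We say that $u'$ is \emph{$(r,\e)$-close} to $u$ if
$$u'\leq u+\e\ \text{ on }X,\qquad|u'-u|\leq\e\ \text{ on }X\setminus B(r),\qquad\int_X|u'-u|\,dV\leq\e.$$

The main step is to move a fixed proportion of the mass of $\Sigma_r$ into the poles.

\begin{prop}\label{prop: absorb}
There is $c\in(0,1)$, depending only on $n$, with the following property. Let $u$ be $r$-balanced with density $f$, and let $\e>0$. Then there is an $r$-balanced function $u'$, which is $(r,\e)$-close to $u$, and whose density $f'$ satisfies
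$$f'\leq f,\qquad f'=f\ \text{ on }B(r/2),\qquad\int_{\Sigma_r}f'\,dV\leq(1-c)\int_{\Sigma_r}f\,dV.$$
\end{prop}

\begin{proof}
We may assume $\int_{\Sigma_r}f\,dV>0$. Let $u\in\cP(\psi)$ with $\psi$ admissible, and let $\omega_Y\leq\pi^*\omega_\psi$ be a K\"ahler form on $Y$. Over each ball we use the chart of $Y$ given by $z=(w,wt)$. In this chart $E_i=\{w=0\}$, the rotations act on $w$ alone, and $dV=|w|^{2n-2}\beta^n$.

Fix $\rho\in(0,1/2)$. By the assumptions on $f$, there are finitely many boxes
$$W_j'=\{a_j<|w|<b_j\}\times U_j\Subset\Sigma_r$$
with disjoint closures, such that $a_j\geq(1-\rho)b_j$, $\operatorname{diam}U_j\leq\rho$, the density $f$ equals a constant $f_j>0$ on $W_j'$, and
$$\sum_jf_j|W_j'|\geq\frac12\int_{\Sigma_r}f\,dV.$$
Let $B_{i(j)}(r)$ be the ball that contains $W_j'$. Choose boxes $W_j\Subset W_j'$ with $|W_j|=|W_j'|/2$. Note that $\pi(\widehat W_j)\Subset B_{i(j)}(r)$. The construction below depends on $\rho$ and on a second parameter $\eta>0$.

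\medskip
{\bf Step 1.} We construct a more singular function below $u$.

Let $u^\delta\geq u$ be the regularization of $u$ near the boxes, obtained by convolving a local potential of $\omega_u$ in the coordinates $z$. It converges to $u$ uniformly on $\bigcup_j\overline{W_j'}$. A constant lower bound for the Monge-Amp\`ere density is preserved by convolution (see \cite[Section 5]{BT76}). So $\omega_{u^\delta}^n\geq f_j\,dV$ on $\overline{W_j}$ for small $\delta$.

Take $\chi\in C_c^\infty(\bigcup_jW_j')$ with $0\leq\chi\leq1$ and $\chi=1$ near $\bigcup_j\overline{W_j}$. Given $s>0$, choose $\delta$ so small that $u^\delta<u+s$ on the boxes. Set $\hat u=\max(u,u^\delta+s(\chi-1))$ on $\bigcup_j W'_j$, and $\hat u=u$ elsewhere. Then $u\leq\hat u\leq u+s$ and $\omega_{\hat u}\geq-Cs\,\omega$, and $\hat u=u^\delta$ near $\bigcup_j\overline{W_j}$. Put
$$\tilde u=(1-\vartheta)\hat u+\vartheta\psi-\eta/2,\qquad\alpha=\tfrac12\omega_{u^\delta}.$$
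If we first take $\vartheta\in(0,1/2)$ small, and then $s$ small, we obtain
\begin{equation}\label{eq: tilde}
u-\eta\leq\tilde u\leq u,\qquad\pi^*\omega_{\tilde u}\geq\frac\vartheta2\,\omega_Y+\sum_j\one_{W_j}\alpha.
\end{equation}

On $\overline{W_j}$ we have $\det\alpha\geq2^{-n}f_ja_j^{2n-2}$, and $b_j\leq2a_j$. So Theorem \ref{thm: local} gives wells $\gamma_j$ with compact support in $\widehat W_j$ and with pairwise disjoint sets of poles, such that
\begin{equation}\label{eq: wells}
dd^c\gamma_j\geq-\one_{W_j}\alpha-\e_1\one_{\widehat W_j}\beta,\qquad M(\gamma_j)\geq2c\,f_j|W_j'|,\qquad\sum_j\int_X|\gamma_j|\,dV\leq\eta.
\end{equation}
Here $c\in(0,1)$ depends only on $n$, and we choose $\e_1\leq\eta$ so small that $\e_1\sum_j\one_{\widehat W_j}\beta\leq\vartheta\omega_Y/4$. We extend $\gamma_j$ by zero to $Y$.

By \eqref{eq: tilde} and \eqref{eq: wells}, the functions
$$\varphi_j=\tilde u+\gamma_j,\qquad\varphi=\tilde u+\sum_j\gamma_j$$
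define currents on $Y$ that dominate $\vartheta\omega_Y/4$. In particular they descend to $\omega$-psh functions on $X$. They are admissible: since the weights are rational, each $\gamma_j$ has the singularities of a rational power of a coherent ideal, and we can principalize these ideals by further blow-ups over $S$. Their Lelong numbers at $p_i$ are still $\lambda_i$, because the $\gamma_j$ are bounded near a general point of $E_i$.

\medskip
{\bf Step 2.} Set $M_j=\int_X\MA(u)-\int_X\MA(\varphi_j)$. We show that
\begin{equation}\label{eq: masses}
M_j\geq M(\gamma_j),\qquad\omega_\varphi^n(\{p_i\})-\omega_u^n(\{p_i\})=\sum_{i(j)=i}M_j.
\end{equation}
The truncation $\gamma_j^L=\max(\gamma_j,-L)$ satisfies the same bound on $dd^c$ as $\gamma_j$ in \eqref{eq: wells}. As $L\to\infty$, the compact sets $\{\gamma_j\leq-L\}$ shrink to the poles of $\gamma_j$.

Let $O\Subset\widehat W_j\setminus\overline{W_j}$ be a neighborhood of these poles. On $O$, the function $\gamma_j^L+\e_1|x|^2$ is psh, and $\pi^*\omega_{\tilde u}\geq\e_1\beta$. Since $\tilde u+\gamma_j^L\in\cP(\psi)$, we get for large $L$
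$$\int_X\MA(u)=\int_X\MA(\tilde u+\gamma_j^L)\geq\int_{X\setminus\pi(O)}\MA(\varphi_j)+\int_O(dd^c\gamma_j^L+\e_1\beta)^n.$$
By Stokes' theorem, the last integral equals $\int_O(dd^c\gamma_j+\e_1\beta)^n$, which is at least $M(\gamma_j)$. Shrinking $O$ gives the inequality in \eqref{eq: masses}.

Next take $L$ so large that the sets $\{\gamma_j\leq-L\}$ are disjoint. Put
$$\phi_0=\tilde u+\sum_j\gamma_j^L\in\cP(\psi),\qquad\phi_j=\phi_0+\gamma_j-\gamma_j^L\in\cP(\varphi_j).$$
The Monge-Amp\`ere operator is local on $X\setminus S$, so
$$\MA(\phi_0)-\MA(\varphi)=\sum_j\big(\MA(\phi_0)-\MA(\phi_j)\big).$$
The $j$-th term is carried by $B_{i(j)}(r)$ and has integral $M_j$. Also $\omega_\varphi^n(B_i(r))=\omega_{\phi_0}^n(B_i(r))$, by Stokes' theorem. Integrating over $B_i(r)$ gives the equality in \eqref{eq: masses}.

\medskip
{\bf Step 3.} We locate the mass that has been moved into the poles.

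Let $v=P[\varphi](u)$ and $v_j=P[\varphi_j](u)$. Then
\begin{equation}\label{eq: sandwich}
u-\eta+\sum_l\gamma_l\leq v\leq v_j\leq u,\qquad v_j\geq u-\eta+\gamma_j.
\end{equation}
By Lemma \ref{lem: rooftop}, $\MA(v)$ is carried by $\{v=u\}\subset\{v=v_j\}$. With \eqref{eq: max}, this gives $\MA(v)\leq\MA(v_j)\leq\MA(u)$. Hence the measures
$$\sigma=\MA(u)-\MA(v),\qquad\sigma_j=\MA(u)-\MA(v_j)$$
satisfy $0\leq\sigma_j\leq\sigma\leq f\,dV$. By Step 2, $\sigma_j(X)=M_j$ and $\sigma(X)=\sum_jM_j$. We claim that, as $\eta\to0$ with the boxes fixed,
\begin{equation}\label{eq: claim}
\sigma_j(X\setminus W_j)\to0,\qquad\int_{W_j}w^k\,d\sigma_j\to0\quad\text{for every }k\geq1.
\end{equation}

Locally on $\Omega=X\setminus(S\cup\overline{W_j})$, we have $dd^c\gamma_j\geq-C\eta\,\omega$. Since $\gamma_j\leq0$ and $\gamma_j\to0$ in $L^1$, the Chern-Levine-Nirenberg inequality shows that $\gamma_j\to0$ in capacity, locally on $\Omega$. By \eqref{eq: sandwich}, the locally uniformly bounded functions $\hat v=\max(v_j,u-1)$ then converge to $u$ in capacity, locally on $\Omega$. Plurifine locality and the convergence theorem \cite[Theorem 4.26]{GZ17} give
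$$\MA(v_j)\geq(\hat v-u+1)\,\MA(\hat v)\longrightarrow\MA(u)\qquad\text{weakly on }\Omega.$$
Thus $\sigma_j(K)\to0$ for every compact set $K\subset\Omega$. As $\sigma_j\leq f\,dV$, the first part of \eqref{eq: claim} follows.

For the second part, take $\chi_0\in C_c^\infty(B_{i(j)}(2))$ equal to $1$ near $\overline{B_{i(j)}(1)}$. The function $w^k=z_1^k$ is holomorphic on the ball and vanishes at its center. Hence
$$\int\chi_0z_1^k\,d\sigma_j=\int\chi_0z_1^k\,(\omega_u^n-\omega_{v_j}^n)=\sum_{l=0}^{n-1}\int(u-v_j)\,dd^c(\chi_0z_1^k)\wedge\omega_u^l\wedge\omega_{v_j}^{n-1-l}.$$
On the support of $dd^c(\chi_0z_1^k)$ we have $0\leq u-v_j\leq\eta$, and each measure $\omega\wedge\omega_u^l\wedge\omega_{v_j}^{n-1-l}$ has mass $V$. So the right-hand side is $O(\eta)$. Together with the first part, this proves \eqref{eq: claim}.

Since $\sigma\geq\sum_j\one_{W_j}\sigma_j$, a comparison of total masses also gives
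\begin{equation}\label{eq: split}
\sigma-\sum_j\one_{W_j}\sigma_j\to0\qquad\text{in total variation, as }\eta\to0.
\end{equation}

\medskip
{\bf Step 4.} We restore the invariance under rotations.

By \eqref{eq: claim}, $M_j\leq f_j|W_j|+o(1)$. So $M_j<f_j|W_j'|$ for small $\eta$, and the function
$$f'=f-\sum_j\frac{M_j}{|W_j'|}\one_{W_j'}$$
is nonnegative. Its integral is $\int_X\MA(\varphi)$. By Proposition \ref{prop: basic}, there is $u'\in\cP(\varphi)$ with $\MA(u')=f'dV$. It follows from \eqref{eq: wells} and \eqref{eq: masses} that $u'$ is $r$-balanced and that $f'$ has the required properties.

It remains to choose $\rho$ and $\eta$ so that $u'$, after adding a constant, is $(r,\e)$-close to $u$. The measure
$$f'dV-\MA(v)=\sigma-\sum_j\frac{M_j}{|W_j'|}\one_{W_j'}\,dV$$
is carried by $B(1)$. We test it on one of the balls $B_i(1)$ against a monomial $\Phi=z^I\bar z^J$. After conjugation we may assume $k=|I|-|J|\geq0$.

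For $i(j)=i$, pick $t_j\in U_j$ and put $z^{(j)}=(b_j,b_jt_j)$. On $W_j'$ we have $|z-(w/|w|)z^{(j)}|\leq2\rho$. Consequently
$$\Phi(z)=\Phi(z^{(j)})\,(w/b_j)^k+O(\rho)\qquad\text{on }W_j',$$
with a constant that depends only on $\Phi$. If $k\geq1$, then $\int_{W_j'}w^kdV=0$ and $\int_{W_j}w^kd\sigma_j\to0$. If $k=0$, we use $\sigma_j(W_j)-M_j\to0$. In both cases \eqref{eq: split} gives
$$\limsup_{\eta\to0}\Big|\int_{B_i(1)}\Phi\,\big(f'dV-\MA(v)\big)\Big|\leq C_\Phi V\rho.$$
These monomials span a dense subspace of $C(\overline{B_i(1)})$. By a diagonal argument, there is a sequence of parameters $(\rho,\eta)\to(0,0)$ along which $\MA(u')-\MA(v)\to0$ weakly.

Along this sequence, $u'$ and $v$ lie in the same class $\cP(\varphi)$, although this class varies. Their densities are at most $\sup f$, and their masses are at least $\int_{B(r/2)}f\,dV>0$. Theorem \ref{main: stability} therefore gives $\sup|u'-v|\to0$, once constants are added to $u'$. By \eqref{eq: wells} and \eqref{eq: sandwich}, $u'$ is eventually $(r,\e)$-close to $u$.
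\end{proof}

We can now halve the radius.

\begin{lemma}\label{lem: halve}
If $u$ is $r$-balanced and $\e>0$, then there is an $r/2$-balanced function which is $(r,\e)$-close to $u$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{prop: absorb} repeatedly, with errors whose sum is $\e/2$. This gives $r$-balanced functions $u_j\in\cP(\psi_j)$, all $(r,\e/2)$-close to $u$. If $f$ is the density of $u$, their densities satisfy $f_j\leq f$, $f_j=f$ on $B(r/2)$, and $\int_{\Sigma_r}f_j\,dV\to0$.

Let $f_j'$ be constant on each $B_i(r/2)$ and zero elsewhere, with the same integral as $f_j$ over each $B_i(r)$. Solve $\MA(v_j)=f_j'\,dV$ in $\cP(\psi_j)$. Then $v_j$ is $r/2$-balanced. The densities $f_j,f_j'$ are uniformly bounded, their integrals are at least $\int_{B(r/2)}f\,dV>0$, and $f_j-f_j'\to0$ in $L^1$. By Theorem \ref{main: stability}, $\operatorname{osc}(u_j-v_j)\to0$. We take $v_j$ plus a suitable constant, with $j$ large.
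\end{proof}

\begin{proof}[Proof of Theorem \ref{main: green}]
Since \eqref{eq: lelong} holds for small $\lambda_i$, it suffices to prove the second statement. Let $\omega_Y$ be a K\"ahler form in the class \eqref{eq: lelong}, and write
$$\omega_Y+\sum_i\lambda_i[E_i]=\pi^*\omega_{\psi_0}.$$
The function $\psi_0$ is admissible. It equals $\lambda_i\log|z|+O(1)$ near $p_i$, so its atom there is $\lambda_i^n$. By Proposition \ref{prop: basic}, there is $u_0\in\cP(\psi_0)$ with
$$\MA(u_0)=\sum_i\frac{m_i-\lambda_i^n}{|B_i(1)|}\one_{B_i(1)}\,dV.$$
This function is $1$-balanced.

Suppose that a $2^{-k}$-balanced function $u_k$ has been constructed. Lelong numbers are upper semicontinuous for the $L^1$ topology. So there is $\eta_k\in(0,1)$ such that every $\omega$-psh function at $L^1$ distance at most $\eta_k$ from $u_k$ has Lelong number at most $\lambda_i+2^{-k}$ at each $p_i$. Put $\e_k=2^{-k-1}\min_{l\leq k}\eta_l$. By Lemma \ref{lem: halve}, there is a $2^{-k-1}$-balanced function $u_{k+1}$ which is $(2^{-k},\e_k)$-close to $u_k$.

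The sequence $u_k+\sum_{l\geq k}\e_l$ is decreasing, and it converges uniformly on compact subsets of $X\setminus S$. Its limit $g$ is thus $\omega$-psh, and is finite and continuous on $X\setminus S$. Hence $\omega_{u_k}^n\to\omega_g^n$ weakly. The measure $\omega_{u_k}^n$ is carried by $B(2^{-k})$ and gives the mass $m_i$ to $B_i(2^{-k})$. Therefore $\omega_g^n=\sum_im_i\delta_{p_i}$.

Finally, $g\leq u_0+1$ gives $\nu(g,p_i)\geq\lambda_i$. The bound $\|g-u_k\|_{L^1}\leq\eta_k$ gives $\nu(g,p_i)\leq\lambda_i+2^{-k}$ for every $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main: density}]
If $F=0$, this is Theorem \ref{main: green}. Otherwise, choose $m_i'>m_i$ with $\sum_im_i'=V$, and run the above construction for the masses $m_i'$. In the proof of Lemma \ref{lem: halve}, the new density on $B(r/2)$ can be taken arbitrarily close to the old one. So we can keep the densities of the $u_k$ uniformly bounded. Their atoms then tend to $m_i'$.

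We thus obtain an admissible function $\psi\leq0$, with positive Lelong numbers at $S$, whose atom at $p_i$ is some $m_i''>m_i$. Put $s_i=(m_i/m_i'')^{1/n}<1$. On $B_i(1)$, replace $\psi$ by $\max(\psi,s_i\psi-C)$, with $C$ so large that nothing changes near $\partial B_i(1)$. The new function $\psi'$ equals $s_i\psi-C$ near $p_i$. It is admissible, and its atom at $p_i$ is $m_i$. By Proposition \ref{prop: basic}, the equation $\MA(u)=F\omega^n$ has a solution in $\cP(\psi')$, and this is the required function.
\end{proof}

\end{document}
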